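\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\cc}{{\mathbb C}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\bM}{{\bf M}}

\begin{document}

\title[Poincar\'e reducibility]{Poincar\'e reducibility for moduli spaces of local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the natural maps between character varieties of projective varieties become projections of a product after passing to finite coverings. This gives a unique decomposition into simple factors, and a structure theorem for cohomology jump loci of any rank.
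\end{abstract}

\maketitle

\section{Introduction}

The rank one local systems on a smooth projective variety $X$ form a finite union of algebraic tori. The subtori and homomorphisms which come from geometry are governed by polarizable Hodge structures of weight one, so Poincar\'e's reducibility theorem applies: after an isogeny, each such homomorphism is a projection onto a factor. The purpose of this paper is to prove the same thing in every rank.

In higher rank the character variety $M_B(X,r)$ has no group law. What remains of the Hodge structure is the action of $\cc^{\ast}$ which rescales the Higgs field \cite{Hitchin} \cite{hbls}. This action is continuous, but not algebraic for the Betti structure. The objects to consider are the algebraic subvarieties which it preserves, and the algebraic maps which commute with it. They include the irreducible components of character varieties and of their cohomology jump loci, and the maps given by pullback, tensor product and determinant.

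Our main result, Theorem \ref{main}, concerns any such map $\varphi:Z\to Z'$ with $Z$ irreducible. It says that the normalization of $Z$ has the form
$$
Z^{\nu}\cong (F\times S)/\Gamma
$$
with $\Gamma$ finite, and that $\varphi$ is the projection to $S$ followed by a finite map. For example, fix a smooth subvariety $X'\subset X$ and a component of $M_B(X,r)$. The local systems in that component having a prescribed restriction to $X'$ are parametrized by finite images of a single variety $F$, which does not depend on the restriction.

In rank one, the structure of these subvarieties is known from the work of Green and Lazarsfeld \cite{GL} and Simpson \cite{Subspaces}; see also \cite{BudurWang}. In higher rank, Arapura \cite{Arapura} studied jump loci by means of the hyperk\"ahler structure of Hitchin and Fujiki \cite{Hitchin} \cite{Fujiki}. The closest result to ours is the recent theorem of Tran \cite{Tran}, who describes the normalized components of jump loci in rank two and finds that they are built from tori and from character varieties of Deligne--Mumford curves, by products and finite quotients. His proof uses the classification of rank two local systems \cite{CorletteSimpson}, and he points out that little is known about the global geometry in higher rank. To our knowledge, reducibility for general pullback maps was open in every rank $r\geq 2$.

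The local part of the argument rests on a familiar fact: hyperk\"ahler submanifolds are totally geodesic. Verbitsky used this to study families of compact trianalytic subvarieties \cite{Verbitsky}. Here it makes $\varphi$ a local Riemannian product on a dense open set. That open set is incomplete in general, and $Z$ is singular and noncompact, so the usual passage from local to global products, as in \cite{Beauville}, is not available.

We replace it by growth estimates. The energy of the harmonic metric is comparable to the square of the logarithm of the traces, a comparison familiar from \cite{DDW}. This makes parallel transport between the fibers of $\varphi$ complete and algebraic, with relatively compact monodromy. The essential step is Proposition \ref{finite}, that the monodromy is finite. As in the classical theorem, it depends on a polarization. If the monodromy were infinite, the polarization would produce a nonconstant holomorphic Hamiltonian whose real part grows too slowly for an affine variety.

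Having obtained the product, we deduce that each of our varieties is isogenous to a product of simple ones, in an essentially unique way (Theorem \ref{complete}). The last section returns to jump loci. In any rank, a normalized component is the quotient of $F\times T$ by a free action of a finite abelian group, where $T$ is a torus and the determinant is constant along $F$ (Theorem \ref{jump}). This extends the product structure in \cite{Tran}. We do not identify $F$ as is done there for rank two.

{\em Conventions:} Varieties are reduced and of finite type over $\cc$, and projective varieties are connected. On an affine variety we choose a closed embedding in affine space and put $\lambda(y)=\log(2+|y|)$. We write $a\lesssim b$ if $a\leq cb$ for a constant $c$, and $a\asymp b$ if this holds in both directions. For a finite morphism $e$ of affine varieties, $\lambda\circ e\asymp\lambda$.

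\section{The moduli space of a curve}

Let $C$ be a smooth projective curve of genus at least two. The points of the affine variety $M=M_B(C,r)$ are the semisimple local systems of rank $r$. Each has a harmonic metric \cite{Corlette} \cite{Donaldson} and an associated Higgs bundle $(E,\theta)$. Let $M^s\subset M$ be the smooth open set of irreducible local systems. We need the following standard facts; for the first three see \cite{Hitchin} \cite{Fujiki} \cite[\S\S 6,7]{Moduli}.

\begin{enumerate}
\item[(H1)] The action $t\cdot(E,\theta)=(E,t\theta)$ of $\cc^{\ast}$ on $M$ is continuous. As $t\to 0$, each orbit converges to a fixed point in the zero fiber of the Hitchin map. That fiber is compact.
\item[(H2)] The function $f=\frac12\|\theta\|^2_{L^2}$ is continuous on $M$ and additive under direct sums. It is a constant multiple of the energy of the harmonic metric.
\item[(H3)] The $L^2$ metric $g$ on $M^s$ is hyperk\"ahler, with complex structures $I$, $J$, $K=IJ$ and K\"ahler forms $\omega_I=g(I\cdot,\cdot)$, etc. Here $J$ is the Betti structure. An element $t$ of the unit circle acts by an isometry and multiplies $\omega_J+i\omega_K$ by $t$. The actions of $\rr_{>0}$ and of the circle are generated by $\xi={\rm grad}\,f$ and $I\xi$, and $|\xi|^2\leq 2f$.
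\item[(H4)] There is a constant $\kappa>0$, independent of $C$ and $r$, such that $\kappa[\omega_I]\in H^2(M^s,\qq)$.
\end{enumerate}

The inequality in (H3) holds because $I\xi$ is represented by the variation $i\theta$ of the Higgs field, and passing to the quotient by the gauge group does not increase norms. Property (H4) holds because a universal multiple of $\omega_I$ is the curvature of the determinant line bundle \cite{Quillen} \cite{BiswasSchumacher}.

Put $d^c_Jf=-df\circ J$ and $d^c_Kf=-df\circ K$. Cartan's formula for $I\xi$, applied to $\omega_J+i\omega_K$, gives Hitchin's identities
\begin{equation}\label{potential}
\omega_J=dd^c_Jf,\qquad \omega_K=dd^c_Kf.
\end{equation}
The form $\sigma=\omega_K+i\omega_I$ is holomorphic symplectic for $J$. From now on ``holomorphic'' and ``algebraic'' refer to the Betti structure. Put $\ell=\sqrt{1+f}$, so that $|d\ell|\leq 1$.

\begin{lemma}\label{growth}
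On $M$ we have $\ell\asymp\lambda$. In particular $f$ is proper.
\end{lemma}
\begin{proof}
Let $\rho$ be semisimple and let $u:\widetilde C\to GL(r)/U(r)$ be its harmonic metric. Fix a conformal metric on $C$. The target has nonpositive curvature, so the Bochner formula \cite{EellsSampson} and the mean value inequality bound $\sup|du|^2$ by a constant times the energy. Hence $\log(2+|{\rm tr}\,\rho(\gamma)|)\lesssim\ell$ for each $\gamma\in\pi_1(C)$. Finitely many traces generate the coordinate ring of $M$, so $\lambda\lesssim\ell$.

For the converse, view $\rho$ as a tuple of matrices indexed by a finite symmetric generating set. Its conjugation orbit is closed, so we may assume that it has minimal norm in its orbit. The tuples with this property form a closed cone, which meets the common zero set of the invariants of positive degree only at the origin (compare \cite{KempfNess}). By compactness of the unit sphere in this cone,
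$$
\|\rho\|\lesssim\max_i|p_i(\rho)|^{1/\deg p_i},
$$
where the $p_i$ are homogeneous generators of the invariants. So each generator of $\pi_1(C)$ moves the origin of $GL(r)/U(r)$ by a distance $\lesssim\lambda(\rho)$.

Fix a triangulation of $C$. Send one lift of each vertex to the origin, and extend equivariantly, using geodesics on edges and geodesic cones on triangles. By nonpositive curvature this map has Lipschitz constant $\lesssim\lambda(\rho)$. The harmonic map minimizes energy, so $f\lesssim\lambda^2$.
\end{proof}

Reducible local systems are handled by a stratification. A type $\tau$ is an unordered list of pairs $(r_i,m_i)$ of positive integers with $\sum m_ir_i=r$. The map
$$
\prod_iM_B(C,r_i)\to M,\qquad (L_i)\mapsto\bigoplus_iL_i^{\oplus m_i}
$$
is proper by (H2) and Lemma \ref{growth}, hence finite. Let $N_\tau$ be the open set where the $L_i$ are irreducible and pairwise distinct. Counting irreducible constituents, first with and then without multiplicity, shows that $N_\tau$ is a union of fibers. Each of these fibers is a free orbit of the finite group permuting equal pairs $(r_i,m_i)$.

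The quotient $P_\tau$ of $N_\tau$ by this group is therefore smooth, and maps by a finite bijection onto a locally closed subset of $M$. These subsets partition $M$. With the metric $\sum m_ig_i$ and the restriction $\sum m_if_i$ of $f$, the manifold $P_\tau$ satisfies (H3), (H4) and \eqref{potential}.

We use $\bM$ and $\bM'$ for finite products of spaces $M_B(C_j,r_j)$. Everything above applies to them, with $f$ the sum of the functions on the factors and with products of the $P_\tau$ as strata.

\section{Hodge varieties}

It is convenient to allow finite maps to $\bM$ rather than just subvarieties.

\begin{definition}
A Hodge variety is an affine variety $Z$ with a continuous action of $\cc^{\ast}$ on its complex points, which admits a finite equivariant morphism $e:Z\to\bM$ for some $\bM$. A Hodge morphism is an equivariant algebraic morphism between Hodge varieties.
\end{definition}

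Products of Hodge varieties, and Zariski closed invariant subsets of them, are again Hodge varieties. Our terminology is independent of the notion of Hodge subvariety used in \cite{Tran}.

\begin{example}\label{examples}
Suppose $X$ is a smooth projective variety and $G$ a reductive group. Then $M_B(X,G)$, with its reduced structure, is a Hodge variety. So are the jump loci
$$
\Sigma^i_k(X,r)=\{L\in M_B(X,r):\dim H^i(X,L)\geq k\}.
$$
Pullbacks along morphisms $X'\to X$, and maps induced by homomorphisms of reductive groups, are Hodge morphisms.
\end{example}

Indeed, the Lefschetz theorem, followed if necessary by a ramified covering, gives a curve $C\to X$ of genus at least two which is surjective on fundamental groups. Then $M_B(X,r)\to M_B(C,r)$ is a closed embedding. The action is functorial \cite{hbls}. For general $G$ it is continuous, and a faithful representation gives a finite map to some $M_B(X,r)$ \cite[\S 9]{Moduli}. The jump loci are closed by semicontinuity on the representation space. They are invariant because $H^i(X,L)$ is the Dolbeault cohomology of $(E,\theta)$ \cite[\S 2]{hbls}, whose dimension is unchanged by rescaling $\theta$.

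One may also take for $X$ a connected normal proper variety or Deligne--Mumford stack. By \cite[\S 8]{Vmanifolds}, the action on $M_B(X,G)$ is then continuous, and restriction to a smooth projective covering is finite and equivariant. So $M_B(X,G)$ is again a Hodge variety.

\begin{proposition}\label{structure}
The irreducible components of a Hodge variety are invariant and have even dimension.

Suppose $Z$ is irreducible, with normalization $Y$, and $e:Z\to\bM$ is finite and equivariant. There is a smooth Zariski open set $Y^\circ\subset Y$, with complement of codimension at least two, which maps homeomorphically onto an invariant open subset of $Z$. The map $e$ induces an equivariant \'etale map from $Y^\circ$ to a totally geodesic hyperk\"ahler submanifold of a stratum $P$.
\end{proposition}
\begin{proof}
The irreducible components of a complex variety are the closures of the connected components of the locus where it is a topological manifold. A connected group of homeomorphisms therefore preserves each of them.

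Suppose $Z$ is irreducible, and let $P$ be the stratum whose image contains the generic point of $e(Z)$. The variety $Z_P=(Z\times_{\bM}P)_{\rm red}$ maps by a finite bijection onto an invariant open subset of $Z$. It is finite over its image $D\subset P$, which is closed and invariant.

The regular points of $D$ are those near which it is a $C^\infty$ submanifold \cite[\S 2]{Milnor}, so $D_{\rm reg}$ is invariant. Let $D^\circ\subset D_{\rm reg}$ be the Zariski open set over which $Z_P$ is \'etale. This is also the locus over which $Z_P\to D_{\rm reg}$ is a topological covering, so it is invariant. Its preimage $Y^\circ\subset Z_P$ is smooth and maps by a finite bijection onto an open set $Z^\circ\subset Z$. Thus $Y^\circ$ is the part of $Y$ lying over $Z^\circ$.

The tangent spaces of $D^\circ$ are stable under $J$. The element $i\in\cc^{\ast}$ preserves $D^\circ$ and carries $J$ to $K$, so they are also stable under $K$. Hence $D^\circ$ is a hyperk\"ahler submanifold, of even complex dimension. Its second fundamental form $\beta$ is complex bilinear for both $I$ and $J$. Therefore
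$$
IJ\beta(u,v)=\beta(Iu,Jv)=JI\beta(u,v),
$$
and $\beta=0$.

Finally $Z-Z^\circ$ is a Hodge variety of smaller dimension. Its components have even dimension by what we have just proved, so its codimension is at least two.
\end{proof}

In particular $Y^\circ$ inherits (H3), (H4) and \eqref{potential}. The function $f$ is continuous on all of $Y$, and $\ell\asymp\lambda$ there.

\section{Parallel transport}

In this section and the next, $Z$ is an irreducible Hodge variety with a finite equivariant map $e:Z\to\bM\times\bM'$. Let $Y^\circ\subset Y$ be given by Proposition \ref{structure}, with stratum $P\times P'$. Let $\psi:Y\to\bM'$ be the second component of $e$, and let $B$ be the Zariski closure of its image. We write $f$ for the function coming from $\bM\times\bM'$ and $f'$ for the one on $\bM'$. Thus $0\leq f'\circ\psi\leq f$.

Since $Y^\circ$ is totally geodesic in a Riemannian product, the map $d\psi:TY^\circ\to\psi^{\ast}TP'$ is parallel. It also commutes with $I,J,K$. Let $V$ be its kernel and $H$ the orthogonal complement of $V$. These are parallel subbundles, stable under $I,J,K$. They are therefore holomorphic and integrable, and they make $Y^\circ$ locally a product of hyperk\"ahler manifolds. As $Y^\circ$ is connected, the singular values of $d\psi$ are constant, so
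\begin{equation}\label{lift}
|w|\leq c\,|d\psi(w)|\qquad (w\in H)
\end{equation}
for a constant $c$.

\begin{lemma}\label{hessian}
In a local product decomposition of $Y^\circ$, the function $f$ is a sum $f_V+f_H$ of functions on the two factors. The action of $\cc^{\ast}$ preserves $V$ and $H$.
\end{lemma}
\begin{proof}
The action preserves $V$ because $\psi$ is equivariant. For a section $v$ of $V$ we get $\nabla_v\xi=\nabla_\xi v-[\xi,v]\in V$. The tensor $\nabla\xi$ is the Hessian of $f$, hence symmetric, so it preserves $H$ too. The vanishing of the mixed Hessian gives the first statement. Also $[\xi,w]=\nabla_\xi w-\nabla_w\xi$ lies in $H$ for a section $w$ of $H$, so $\rr_{>0}$ preserves $H$. The circle does so because it acts by isometries.
\end{proof}

Choose a nonempty smooth Zariski open set $B^\circ\subset B$, contained in $\psi(Y^\circ)$ and small enough for the following two conditions. It lifts isomorphically to a locally closed subvariety of $P'$. For every $b\in B^\circ$, the reduced fiber $Y_b$ meets $Y-Y^\circ$ in codimension at least two. Put $U=\psi^{-1}(B^\circ)\subset Y$. On $U\cap Y^\circ$, the map $d\psi$ identifies $H$ with $\psi^{\ast}TB^\circ$.

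\begin{proposition}\label{transport}
The map $U\to B^\circ$ is a holomorphic fiber bundle with normal fibers. It has a flat holomorphic connection which agrees with $H$ on $U\cap Y^\circ$. Parallel transport $\gamma:Y_b\to Y_{b'}$ along any path has these properties:
\begin{enumerate}
\item[(a)] $f\circ\gamma-f$ is constant on each connected component of $Y_b$;
\item[(b)] $\gamma$ preserves $g,I,J,K$ at every $y\in Y^\circ$ such that $\gamma(y)\in Y^\circ$.
\end{enumerate}
\end{proposition}
\begin{proof}
Lift the coordinate vector fields of a chart of $B^\circ$ to sections of $H$. The lifts commute. Since $Y$ is normal and $Y-Y^\circ$ has codimension at least two, they extend to holomorphic vector fields on the whole preimage of the chart. Their local flows identify a neighborhood of any point of $U$ with a product $D\times\Delta$, where $D$ is open in a fiber and $\Delta\subset B^\circ$ is a ball. In particular the fibers are normal. Call the slices $\{y\}\times\Delta$ horizontal. This notion does not depend on the chart.

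If $y\in D\cap Y^\circ$, then the slice through $y$ lies in $Y^\circ$ outside a proper analytic subset. By \eqref{lift} and $|d\ell|\leq1$, the function $\ell$ is locally $c$-Lipschitz on this slice, for the metric which $B^\circ$ inherits from $P'$. Such $y$ are dense in $D$, so by continuity the same holds on every slice. Thus $\ell$ is bounded along any horizontal lift of a path of finite length. As $\ell$ is proper on $Y$, the lift remains in a compact set, and the local product neighborhoods allow it to be continued to the end of the path. This proves the first assertions.

It is enough to prove (a) and (b) inside a trivialization $Y_b\times\Delta$. For a composition of such transports, (b) then holds on a dense open set and extends by continuity.

Suppose $(y,b)$ and $(y,b')$ lie in $Y^\circ$. They can be joined within $(\{y\}\times\Delta)\cap Y^\circ$, because a proper analytic subset does not disconnect $\Delta$. Cover the joining path by local Riemannian products. This gives (b), and Lemma \ref{hessian} shows that $f\circ\gamma-f$ is constant near $y$. In each connected component of the normal space $Y_b$, these points $y$ form a connected dense open set. This gives (a).
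\end{proof}

\section{Finiteness of the monodromy}

Fix $b\in B^\circ$ and a connected component $F$ of $Y_b$. It is a normal irreducible affine variety. The open set $F^\circ=F\cap Y^\circ$ is a hyperk\"ahler manifold satisfying \eqref{potential}, and its complement has codimension at least two. Let $\Gamma$ be the group of holomorphic automorphisms of $F$ given by transport along those loops which preserve $F$. The function $f$ is bounded below, so the constant in Proposition \ref{transport}(a) is zero for an automorphism of $F$. Thus $\Gamma$ preserves $f$.

We will use two forms of Liouville's theorem.

\begin{lemma}\label{liouville}
Let $u$ be a holomorphic function on a normal irreducible affine variety. If $u$ has polynomial growth, then it is regular. If $|{\rm Re}\,u|\lesssim\lambda^2$, then it is constant.
\end{lemma}
\begin{proof}
In the first case, the characteristic polynomial of $u$ over a Noether normalization has entire coefficients of polynomial growth, which are polynomials. The graph of $u$ is then an analytic irreducible component of an algebraic set, so it is algebraic. It maps finitely and bijectively to our normal variety, hence isomorphically.

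In the second case, restrict $u$ to the normalization of a closed algebraic curve, and write $u=\sum a_kz^k$ near a puncture. For $k\geq1$, the Fourier coefficients of ${\rm Re}\,u$ on $|z|=\epsilon$ give
$$
a_{-k}\epsilon^{-k}+\overline{a}_k\epsilon^k=O(\log^2\epsilon),
$$
so $a_{-k}=0$. Therefore $u$ extends to the complete curve and is constant on it. This holds for every curve, so $u$ is constant.
\end{proof}

Let $A_k$ be the Banach space of holomorphic functions on $F$ for which $\sup|u|e^{-k\ell}$ is finite. By Lemmas \ref{growth} and \ref{liouville}, the union of the $A_k$ is the ring of regular functions on $F$. A Banach space of at most countable dimension is finite dimensional, so this is true of each $A_k$.

Choose $k$ so that $A_k$ generates the ring, and embed $F$ in the dual space $A_k^{\vee}$. The group $\Gamma$ acts faithfully on $A_k$ and preserves its norm. Its closure $\overline\Gamma\subset GL(A_k^{\vee})$ is therefore a compact Lie group, which preserves $F$ and $f$.

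The polarization enters through the next lemma. By Hartogs' theorem, $\sigma$ extends to a closed holomorphic form on $Y_{\rm reg}$. We continue to write $\omega_I$ for its imaginary part.

\begin{lemma}\label{flux}
If $\eta$ is the vector field on $F$ defined by an element of the Lie algebra of $\overline\Gamma$, then $\iota_\eta\omega_I$ is exact on $F_{\rm reg}$.
\end{lemma}
\begin{proof}
Removing an analytic subset of codimension at least two does not change the second cohomology of a manifold. So by (H4) there is a hermitian line bundle with connection on $Y_{\rm reg}$ whose curvature is a nonzero constant multiple of $\omega_I$. Denote its holonomy around a loop $\delta$ by ${\rm hol}(\delta)$.

Let $\delta$ be a smooth loop in $F_{\rm reg}$, and let $\gamma\in\Gamma$. Transporting $\delta$ to $\gamma\delta$ sweeps out a cylinder in $Y_{\rm reg}$. One of its directions is vertical and the other horizontal. These are orthogonal for $\omega_I$ on $Y^\circ$, and by continuity on $U\cap Y_{\rm reg}$. The curvature therefore vanishes on the cylinder, and
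$$
{\rm hol}(\gamma\delta)={\rm hol}(\delta).
$$
By continuity this holds for all $\gamma\in\overline\Gamma$. Differentiating along the flow of $\eta$ gives $\int_\delta\iota_\eta\omega_I=0$ for every $\delta$.
\end{proof}

\begin{proposition}\label{finite}
The group $\Gamma$ is finite.
\end{proposition}
\begin{proof}
Otherwise $\overline\Gamma$ contains a circle, acting nontrivially on $F$. Let $\eta$ be its generator. The circle acts linearly on $A_k^\vee$, so its action on $F$ extends to an algebraic action of the multiplicative group. We denote this by $a\ast y$, to distinguish it from the action on Higgs fields.

Consider $\alpha=d^c_Kf$ on $F^\circ$. By Proposition \ref{transport}, every $\gamma\in\Gamma$ preserves $\alpha$ on $F^\circ\cap\gamma^{-1}F^\circ$. By continuity so does every $\gamma\in\overline\Gamma$. Hence the Lie derivative of $\alpha$ along $\eta$ vanishes, and \eqref{potential} gives
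$$
\iota_\eta\omega_K=-d(\alpha(\eta)).
$$
With Lemma \ref{flux}, this shows that the holomorphic form $\iota_\eta\sigma$ is exact on $F^\circ$. We obtain a holomorphic function $\mu$ with $d\mu=\iota_\eta\sigma$ and ${\rm Re}\,\mu=-\alpha(\eta)$. It extends to $F$ by normality. It is constant on the orbits of $\ast$, since $d\mu(\eta)=\sigma(\eta,\eta)=0$. On $F^\circ$ we have
\begin{equation}\label{mubound}
|{\rm Re}\,\mu|\leq|df|\,|\eta|\lesssim\ell\,|\eta|.
\end{equation}

It remains to bound $|\eta|$ at a suitable point of each orbit. Fix $y\in F^\circ$. Then $a\ast y\in F^\circ$ for all but finitely many $a$, and $f(a\ast y)$ depends only on $|a|$. So $v(s)=f(e^s\ast y)$ is a smooth nonnegative function on $\rr$. Pulling back $\omega_J=dd^c_Jf$ to the orbit gives
$$
v''(s)=|\eta|^2(a\ast y)\qquad\mbox{whenever }|a|=e^s\mbox{ and }a\ast y\in F^\circ.
$$
For some $s_0\in[-1,1]$ we have
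$$
v''(s_0)=v(1)-2v(0)+v(-1)\leq v(1)+v(-1).
$$
The action $\ast$ is linear, so $\ell(a\ast y)\lesssim\lambda(y)$ for $e^{-1}\leq|a|\leq e$, uniformly in $y$. Choose $a$ with $|a|=e^{s_0}$ and $a\ast y\in F^\circ$. At this point both $\ell$ and $|\eta|$ are $\lesssim\lambda(y)$. By \eqref{mubound},
$$
|{\rm Re}\,\mu(y)|=|{\rm Re}\,\mu(a\ast y)|\lesssim\lambda(y)^2 .
$$
By continuity this holds on all of $F$, and Lemma \ref{liouville} says that $\mu$ is constant. As $\sigma$ is nondegenerate on $F^\circ$ we get $\eta=0$, a contradiction.
\end{proof}

\section{The product decomposition}

Finite monodromy gives an analytic product over a covering of $B^\circ$. To see that it is algebraic and extends over all of $B$, we need one more estimate for $f$. It comes from the action of $\rr_{>0}$.

\begin{theorem}\label{main}
Suppose $\varphi:Z\to Z'$ is a Hodge morphism with $Z$ irreducible. Then there are normal irreducible affine varieties $F$ and $S$, a finite group $\Gamma$ acting faithfully on each, an algebraic isomorphism
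$$
Z^\nu\cong(F\times S)/\Gamma,
$$
and a finite morphism $q:S\to Z'$, such that the composition $F\times S\to Z\to Z'$ equals $q\circ{\rm pr}_2$. The induced map $S\to q(S)^\nu$ is \'etale in codimension one.
\end{theorem}
\begin{proof}
Suppose first that $Z'=\bM'$. Combining $\varphi$ with a finite equivariant map $Z\to\bM$, we are in the situation of the previous two sections, with $Y=Z^\nu$ and $\psi$ induced by $\varphi$.

Since $U$ is connected, $\pi_1(B^\circ,b)$ permutes the components of $Y_b$ transitively. The loops which preserve $F$ and act trivially on it form a subgroup of finite index, by Proposition \ref{finite}. Let $S^\circ\to B^\circ$ be the corresponding finite \'etale covering, which is algebraic by the Riemann existence theorem. The group $\Gamma$ acts freely on $S^\circ$ over $B^\circ$. Parallel transport gives a holomorphic map
$$
p:F\times S^\circ\to U,
$$
which is the quotient by the diagonal action of $\Gamma$. Let $q:S\to B$ be the normalization of $B$ in the function field of $S^\circ$. It is finite, and $\Gamma$ acts on $S$.

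By Proposition \ref{transport}(a), there is a function $h$ on $S^\circ$ such that
$$
f(p(y,s))=f(y)+h(s).
$$
We claim that for suitable constants,
\begin{equation}\label{hbound}
f'(q(s))-c_0\leq h(s)\leq c^2f'(q(s))+c_1 .
\end{equation}
The first inequality follows from $f'\circ\psi\leq f$, by fixing one point $y$.

For the second, note that $h$ is $\Gamma$-invariant. So it may be viewed as a function on $U$, where $h\leq f$. In the notation of Lemma \ref{hessian}, the forms $df_H$ glue to a closed one-form on $Y^\circ$, which equals $dh$ on $U\cap Y^\circ$. The fundamental group of $U\cap Y^\circ$ surjects onto that of $Y^\circ$. Therefore $h$ extends to a smooth function on $Y^\circ$, still with $h\leq f$.

Let $\xi_H$ be the component of $\xi$ in $H$. By equivariance, $d\psi(\xi_H)=d\psi(\xi)$ is the gradient of $f'$ on $P'$. So \eqref{lift} gives
$$
dh(\xi)=|\xi_H|^2\leq c^2|d\psi(\xi)|^2=c^2\,d(f'\circ\psi)(\xi).
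$$
Integrate along the orbit of $z\in Y^\circ$ under $\rr_{>0}$, which stays in $Y^\circ$. For $0<t\leq1$ we get
$$
h(z)\leq h(t\cdot z)+c^2f'(\psi(z))\leq f(t\cdot z)+c^2f'(\psi(z)).
$$
Now let $t\to0$. By (H1), the limit of $f(t\cdot z)$ is at most the maximum $c_1$ of $f$ on the zero fiber of the Hitchin map. This proves \eqref{hbound}.

Together with Lemma \ref{growth}, the estimate \eqref{hbound} gives
\begin{equation}\label{pgrowth}
\lambda(p(y,s))\asymp\lambda(y)+\lambda(s),
\end{equation}
where $\lambda(s)$ refers to the affine variety $S$. The coordinates of $p$ are thus locally bounded on the normal variety $F\times S$, so they extend holomorphically. They have polynomial growth, so they are regular by Lemma \ref{liouville}. By \eqref{pgrowth} again, the resulting morphism $p:F\times S\to Y$ is proper, hence finite. It induces a finite birational map $(F\times S)/\Gamma\to Y$, which is an isomorphism because $Y$ is normal. By construction $\psi\circ p=q\circ{\rm pr}_2$.

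Since $\Gamma$ acts faithfully on both factors, $p$ is \'etale outside a subset of codimension two. Proposition \ref{structure}, applied to $B\subset\bM'$, gives an open subset of $B^\nu$ which is a submanifold of $P'$ and has complement of codimension at least two. Over this subset $\psi|_{Y^\circ}$ is a submersion, because it has constant rank $\dim B$. So $F\times S\to B^\nu$ is a submersion outside a subset of codimension two. It follows that $S\to B^\nu$ is \'etale in codimension one.

For general $Z'$, choose a finite equivariant map $e':Z'\to\bM'$ and apply the above to $e'\circ\varphi$. Each $F\times\{s\}$ maps to a finite subset of $Z'$, hence to a point. Restricting to one slice $\{y\}\times S$ defines the required morphism $q:S\to Z'$. It is finite, and \'etale in codimension one over $q(S)^\nu$, because $e'\circ q$ has the corresponding properties.
\end{proof}

In particular, the connected components of the general fibers of $Z^\nu\to q(S)$ are all isomorphic to $F$. Every nonempty fiber of $\varphi$ is a finite union of finite images of $F$.

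\section{Complete reducibility}

Call a finite surjective Hodge morphism between irreducible Hodge varieties an {\em isogeny}. Write $Z_1\sim Z_2$ if some irreducible Hodge variety admits isogenies to both. Taking a dominant component of a fiber product shows that this is an equivalence relation. It is compatible with products.

Every nonempty Hodge variety has a fixed point. Indeed its image in $\bM$ has one by (H1), and the connected group $\cc^{\ast}$ acts trivially on the finite fiber above it. This allows us to express Theorem \ref{main} entirely in terms of Hodge varieties.

\begin{proposition}\label{isogeny}
Suppose $\varphi:Z\to Z'$ is a dominant Hodge morphism between irreducible Hodge varieties. Let $Z_0$ be an irreducible component of the fiber over a fixed point $z_0$. Then $Z\sim Z_0\times Z'$.
\end{proposition}
\begin{proof}
Use the notation of Theorem \ref{main}, but let $p$ now denote the map $F\times S\to Z$. The finite map $q:S\to Z'$ is surjective. Let $R\subset Z\times Z$ be the image of the finite map
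$$
F\times S\times S\to Z\times Z,\qquad(y,s,s')\mapsto(p(y,s),p(y,s')).
$$
Identify $Y^\circ$ with its image in $Z$. We claim that $R$ is the closure of the set of pairs lying on a common leaf of $H$.

Any leaf meets $U$, because $\psi$ has rank $\dim B$ on it. An open piece of the leaf then lies in some $p(\{y\}\times S)$, and by analytic continuation the whole leaf does. So such pairs belong to $R$. Conversely, for fixed $y$ the set of $s\in S^\circ$ with $p(y,s)\in Y^\circ$ is Zariski open, hence connected, so its image lies in one leaf. This gives a dense subset of $R$ and proves the claim. By Lemma \ref{hessian}, $R$ is invariant under $\cc^{\ast}$.

Choose $s_0\in q^{-1}(z_0)$ with $Z_0=p(F\times\{s_0\})$. The invariant closed set $R\cap(Z\times\varphi^{-1}(z_0))$ is the union of the images of $F\times S\times\{s'\}$ for $s'\in q^{-1}(z_0)$. These are irreducible of the same dimension. So the image $W$ of $F\times S\times\{s_0\}$ is an irreducible component, and it is a Hodge variety by Proposition \ref{structure}. The maps
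$$
W\to Z,\ \ (z,z')\mapsto z,\qquad W\to Z_0\times Z',\ \ (z,z')\mapsto(z',\varphi(z))
$$
are equivariant. They are finite and surjective, because this is true after composing with the finite surjection $F\times S\to W$.
\end{proof}

An irreducible Hodge variety of positive dimension is {\em simple} if it is not equivalent under $\sim$ to a product of two Hodge varieties of positive dimension.

\begin{corollary}\label{schur}
A Hodge morphism from a simple Hodge variety is either constant or finite.
\end{corollary}
\begin{proof}
Replace the target by the closure of the image. By Proposition \ref{isogeny}, one of $F$ and $S$ is a point.
\end{proof}

\begin{theorem}\label{complete}
For any irreducible Hodge variety $Z$ there are simple Hodge varieties $Z_1,\ldots,Z_m$ with $Z\sim Z_1\times\cdots\times Z_m$. They are unique up to order and equivalence under $\sim$.
\end{theorem}
\begin{proof}
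Existence follows by induction on the dimension. For uniqueness, suppose $W$ has isogenies to two products $\prod Z_i$ and $\prod T_j$ of simple Hodge varieties. We may assume that $Z_1$ has the largest dimension among all the $Z_i$ and $T_j$. Put $Z'=\prod_{i>1}Z_i$.

Let $W_0$ be a component of the fiber of $W\to Z'$ over a fixed point. It has dimension $\dim Z_1$ and is finite over $Z_1$. So $W_0\sim Z_1$, and $W_0$ is simple. Its map to some $T_j$, say $T_1$, is nonconstant. That map is finite by Corollary \ref{schur}, and surjective by the choice of $Z_1$. Hence $Z_1\sim T_1$.

A general point of $W_0$ is isolated in its fiber for $W\to T_1\times Z'$. By Theorem \ref{main}, this map is therefore finite. Let $W_1$ be a component of the fiber of $W\to T_1$ over a fixed point. It is finite over both $Z'$ and $\prod_{j>1}T_j$, and has the same dimension as they do. Thus $Z'\sim\prod_{j>1}T_j$, and we conclude by induction.
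\end{proof}

\begin{corollary}\label{goursat}
Suppose the irreducible Hodge varieties $Z_1$ and $Z_2$ have no simple factor in common. An invariant irreducible closed subvariety $W\subset Z_1\times Z_2$ which dominates both factors is equal to $Z_1\times Z_2$.
\end{corollary}
\begin{proof}
By Proposition \ref{isogeny} and Theorem \ref{complete}, the simple factors of each $Z_i$ occur among those of $W$, with at least the same multiplicities. The two lists are disjoint, so $\dim W\geq\dim Z_1+\dim Z_2$.
\end{proof}

\section{Cohomology jump loci}

When the target consists of rank one local systems, the factor $S$ can be determined. We state the result for the determinant. The proof applies to any Hodge morphism to $M_B(X,1)$.

\begin{theorem}\label{jump}
Let $X$ be a smooth projective variety and let $Z$ be an irreducible component of $\Sigma^i_k(X,r)$, for any $i$, $k$ and $r$. Then $\det(Z)$ is a translate of an algebraic subtorus of $M_B(X,1)$, and
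$$
Z^\nu\cong(F\times T)/\Gamma .
$$
Here $F$ is a normal irreducible affine variety, $T$ is an algebraic torus, and $\Gamma\subset T$ is a finite subgroup acting diagonally, by translations on $T$. The determinant is induced by a finite \'etale map $T\to\det(Z)$. In particular $Z^\nu\to\det(Z)$ is locally trivial in the \'etale topology.
\end{theorem}
\begin{proof}
By Example \ref{examples} and Proposition \ref{structure}, Theorem \ref{main} applies to $\det:Z\to M_B(X,1)\subset M_B(C,1)$. The metric on the torus $M_B(C,1)$ is flat and translation invariant. So the parallel bundle $d\psi(H)$ is a constant subspace ${\mathfrak a}$ of its Lie algebra. The variety $B=\det(Z)$ is then the Zariski closure of a coset of $\exp{\mathfrak a}$, which is a translate of a subtorus. This linearity also follows from \cite{Subspaces}.

In particular $B$ is smooth. The map $S\to B$ is \'etale in codimension one, so it is \'etale by purity of the branch locus. A connected finite \'etale covering of a torus is a torus, and its covering transformations are translations. Take $T=S$.
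\end{proof}

Corollary \ref{goursat} gives a complementary statement about tensor products. Suppose $Z_1\subset M_B(X,r_1)$ and $Z_2\subset M_B(X,r_2)$ are irreducible components with no common simple factor. Consider the locus of pairs for which $\dim H^i(X,L_1\otimes L_2)$ exceeds its generic value on $Z_1\times Z_2$. It is closed and invariant, so none of its components can dominate both $Z_1$ and $Z_2$.

Our splittings all start from a morphism, which guarantees that one of the two parallel foliations has algebraic leaves. We do not know whether an arbitrary parallel splitting of the nonflat part of the metric must be algebraic.

\begin{question}
Suppose $Z$ is a simple Hodge variety of dimension $2n$ whose metric is not flat. Is the restricted holonomy group of $Y^\circ$ equal to $Sp(n)$?
\end{question}

\end{document}
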